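\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand\RR{{\mathbb R}}
\newcommand\TT{{\mathbb T}}
\newcommand\ZZ{{\mathbb Z}}
\def\SS{{\mathbb S}}
\newcommand\cB{{\mathcal B}}
\newcommand\cJ{{\mathcal J}}
\newcommand\cL{{\mathcal L}}
\newcommand\cS{{\mathcal S}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Large solutions without angular cutoff]
{Global existence of large helical solutions and a macroscopic blow-up criterion\\ for the Boltzmann equation without angular cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spatially inhomogeneous Boltzmann equation without angular cutoff on the three-dimensional torus, for soft and very soft potentials. Every smooth, rapidly decreasing datum invariant under a group of screw motions is shown to generate a unique global $C^\infty$ solution, with no restriction on its size or on its distance to homogeneous states. For data without symmetry, we prove that a singularity cannot be purely kinetic: if a solution breaks down, then a generic smooth velocity average of it loses regularity in the space variable. The main ingredient is a coercivity estimate by which the dissipation of the Fisher information controls the Fisher information with any polynomial weight.
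\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The distribution $f=f(t,x,v)\geq0$ of a dilute gas, with $x\in\TT^3=(\RR/2\pi\ZZ)^3$ and $v\in\RR^3$, is governed by
\begin{equation}\label{eq}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f|_{t=0}=f_0 .
\end{equation}
The collision operator acts in $v$ only:
\[
Q(g,f)=\int_{\RR^3}\int_{\SS^2}B\,\{g'_*f'-g_*f\}\,d\sigma\,dv_* .
\]
As usual, $f'$, $g_*$, $g'_*$ denote the values at $v'$, $v_*$, $v'_*$, where
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
With $\theta$ the angle between $v-v_*$ and $\sigma$, we take
\begin{equation}\label{kernel}
B=|v-v_*|^\gamma b(\cos\theta),\qquad K^{-1}\theta^{-2-2s}\leq b(\cos\theta)\leq K\theta^{-2-2s},\quad 0<\theta\leq\pi,
\end{equation}
\begin{equation}\label{range}
0<s<1,\qquad \gamma<0,\qquad \gamma+2s>-1 .
\end{equation}
The repulsive potential $\rho^{-r}$ gives $\gamma=1-4/r$ and $s=1/r$, so \eqref{range} contains all the soft potentials $1<r<4$. Those with $\gamma+2s<0$, that is $1<r<2$, are called very soft.

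For large data, DiPerna and Lions \cite{DL} constructed renormalized solutions under an angular cutoff. Alexandre and Villani \cite{AV} removed the cutoff at the price of a defect measure. Global smooth solutions without cutoff were first obtained close to a Maxwellian, by Alexandre, Morimoto, Ukai, Xu and Yang \cite{AMUXY} and by Gressman and Strain \cite{GS}. Whether the smallness can be dropped has been the central question since then.

The main general result is conditional. Imbert and Silvestre \cite{IS} proved that, for $0\leq\gamma+2s\leq2$, a solution stays smooth while its mass, energy and entropy densities are bounded and its mass density is bounded below. For very soft potentials, the known criteria \cite{HST2,GHS} require a bound in a weighted space $L^p_v$ with $p>3/(3+\gamma+2s)$. They leave room for a concentration in velocity that no macroscopic measurement would detect. Even for solutions independent of $x$, such a concentration was excluded only recently, by Imbert, Silvestre and Villani \cite{ISV}. Following Guillen and Silvestre \cite{GuS}, they showed that the Fisher information
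\[
I(h)=\int_{\RR^3}\frac{|\nabla h|^2}{h}\,dv
\]
decreases. In the opposite direction, singularities have been constructed for very hard potentials outside the physical range \cite{BCG,JSW,NC}.

Unconditional results for large inhomogeneous data rely on special structure. Besides perturbations of homogeneous solutions \cite{AEP}, there are results in one space variable, most recently that of Zhu \cite{Zhu} for hard spheres, whose argument is limited by scaling to $\gamma\geq1$. There are also the homoenergetic flows, in which the mean velocity is linear in $x$ and hence unbounded; see \cite{CGN,LPZ} for recent work. To our knowledge, none of this gives periodic solutions far from homogeneous states for very soft potentials.

In this paper we extend the Fisher information method to inhomogeneous solutions. The transport term destroys the monotonicity of $I$. In the symmetric class considered below, it produces a Fisher information with weight $|v|$, while soft collisions weaken as $|v|\to\infty$. The key point is that one part of the dissipation is not used in the monotonicity proof of \cite{ISV}. Thanks to the angular singularity, this part controls every polynomial weight (Proposition \ref{coer}). The splitting of the dissipation is due to \cite{GuS,ISV}. Coercivity estimates for the dissipation of $I$ along the Landau flow were obtained in \cite{DGGL,Ji}. The Fisher information has been combined with transport for the delocalized Landau equation \cite{GGP} and for homoenergetic flows \cite{CGN,LPZ}.

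We need the same condition on $b$ as in \cite{ISV}. For functions on $\SS^2$, set
\[
\cB F(\sigma)=\int_{\SS^2}\big(F(\sigma')-F(\sigma)\big)b(\sigma\cdot\sigma')\,d\sigma',\qquad
\Gamma_2(\psi)=\tfrac12\cB|\nabla_\sigma\psi|^2-\nabla_\sigma\psi\cdot\nabla_\sigma\cB\psi .
\]
Let $\Lambda_b$ be the best constant such that, for all smooth, positive, even $F$,
\begin{equation}\label{sphere}
\int_{\SS^2}F\,\Gamma_2(\log F)\,d\sigma\geq\Lambda_b\iint\frac{(F(\sigma')-F(\sigma))^2}{F(\sigma')+F(\sigma)}\,b(\sigma\cdot\sigma')\,d\sigma'd\sigma .
\end{equation}
We assume
\begin{equation}\label{isv}
\gamma^2\leq4\Lambda_b .
\end{equation}
It is proved in \cite{ISV} that $\Lambda_b\geq1$ for every $b$. Thus \eqref{isv} is automatic for $\gamma\geq-2$, and in particular for the inverse power laws with $4/3\leq r<4$. It is also proved there that $\Lambda_b>3$ when $b$ is subordinate to the heat kernel of $\SS^2$, as the kernel of $(-\Delta_{\SS^2})^s$ is. For such $b$, \eqref{isv} holds in the whole range \eqref{range}. For the exact kernels with $1<r<4/3$, the verification of \eqref{isv} in \cite{ISV} is numerical.

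We write $\|h\|_{L^p_\ell}=\|\la v\ra^\ell h\|_{L^p(\RR^3)}$, where $\la v\ra=(1+|v|^2)^{1/2}$. The class $\cS$ consists of the smooth functions on $\TT^3\times\RR^3$ whose derivatives of all orders, including order zero, belong to $L^\infty_xL^\infty_\ell$ for every $\ell$. Let $R_\alpha$ be the rotation of angle $\alpha$ about $e_3$. We call $f_0$ \emph{helical} if
\begin{equation}\label{hel}
f_0(x,v)=g_0(R_{-\kappa x_3}v)
\end{equation}
for some $\kappa\in\ZZ$ and some function $g_0$. Our main result is the following.

\begin{theo}\label{main}
Assume \eqref{kernel}, \eqref{range} and \eqref{isv}. Let $f_0\in\cS$ be non-negative, helical and not identically zero. Then \eqref{eq} has a unique non-negative global classical solution such that
\[
f\in L^\infty([0,T]\times\TT^3;L^\infty_\ell)\qquad\text{for all }T,\ell<\infty .
\]
This solution is helical at all times. Moreover, for $t>0$ it is strictly positive and $f(t)\in\cS$, and
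\[
f\in C^\infty(]0,+\infty[\,\times\TT^3\times\RR^3).
\]
\end{theo}

The profile $g_0$ is an arbitrary non-negative Schwartz function. An example is the local Maxwellian
\[
f_0=\rho_0\,e^{-|v-u(x)|^2/2},\qquad u(x)=A(\cos\kappa x_3,\sin\kappa x_3,0),
\]
with any density $\rho_0$ and any amplitude $A$. It describes a Beltrami flow at arbitrary Knudsen and Mach numbers. For $\kappa=0$ the theorem is that of \cite{ISV}. Reductions of kinetic equations by isometry groups are studied in \cite{DJ,ZF}. The group used here acts transitively on $\TT^3$, so the hydrodynamic bounds hold automatically. For $\gamma+2s\geq0$ the a priori estimates therefore follow from \cite{IS}, and the substance of the theorem is the very soft range.

Our second result requires no symmetry. For $\varphi\in C^M_b(\RR^3)$, define the macroscopic observable
\[
\rho_\varphi(t,x)=\int_{\RR^3}f(t,x,v)\varphi(v)\,dv .
\]

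\begin{theo}\label{crit}
Assume \eqref{kernel}, \eqref{range} and \eqref{isv}. Let $f_0\in\cS$ be non-negative, with $\int f_0(x,v)\,dv>0$ for all $x$. Let $f$ be the maximal classical solution of \eqref{eq}, and suppose that its lifespan $T_*$ is finite. Then, for every integer $M\geq0$, there is a residual set of $\varphi\in C^M_b(\RR^3)$ for which
\[
\limsup_{t\to T_*}\|\rho_\varphi(t)\|_{C^{7(M+1)}(\TT^3)}=+\infty .
\]
\end{theo}

In other words, a solution stays smooth as long as its observables stay smooth in $x$. No integrability in $v$ beyond $L^1$ is assumed, and no bound on the entropy density or lower bound on the mass density is assumed.

These results fall short of the general problem, which remains open. Theorem \ref{main} concerns one invariant class, and we do not prove bounds uniform in time. Theorem \ref{crit} involves derivatives of infinitely many observables, so it does not settle whether the hydrodynamic bounds alone suffice for very soft potentials.

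The paper is arranged as follows. Section \ref{s2} computes the dissipation of the Fisher information and proves the coercivity estimate. Moments are treated in Section \ref{s3}. Section \ref{s4} recalls the local theory and justifies the application of these estimates to solutions. Theorems \ref{main} and \ref{crit} are proved in Sections \ref{s5} and \ref{s6}. We assume \eqref{kernel}, \eqref{range} and \eqref{isv} throughout. Note that \eqref{range} implies $\gamma>-3$.

\section{Dissipation of the Fisher information}\label{s2}

In this section and the next, $t$ and $x$ play no role. Let $N\geq20$ and $w=\la v\ra^{-N}$. We call $h\in C^\infty(\RR^3)$ \emph{admissible} if $h\geq cw$ for some $c>0$ and $|\partial^\alpha h|\leq C_\alpha w$ for every $\alpha$. For such $h$ we set
\[
\xi=\nabla\log h,\qquad H=hh_*,\qquad H'=h'h'_* .
\]
The field $\xi$ and all its derivatives are bounded. The function $H$ and its derivatives are $O((\la v\ra+\la v_*\ra)^{-N})$, and $\la v\ra^2+\la v_*\ra^2$ is conserved in a collision. These facts justify the computations below.

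\subsection{The dissipation functional}

The first variation of $I$ is
\[
I'(h)=-2\Delta\log h-|\nabla\log h|^2=-2\frac{\Delta h}{h}+\frac{|\nabla h|^2}{h^2}.
\]
Define
\begin{equation}\label{defJ}
\cJ(h)=\iiint B\,hh_*\,|\xi'+\xi'_*-\xi-\xi_*|^2\,d\sigma\,dv_*\,dv .
\end{equation}
The next lemma is the computation of \cite{GuS,ISV}. We repeat it in order to retain the term $\cJ$.

\begin{lemm}\label{diss}
For admissible $h$,
\[
\int I'(h)\,Q(h,h)\,dv\leq-\frac14\cJ(h).
\]
\end{lemm}

\begin{proof}
Write $v=V+\varrho\sigma$ and $v_*=V-\varrho\sigma$, so that $dv\,dv_*=8\varrho^2dV\,d\varrho\,d\sigma$. A collision changes only $\sigma$. Put $a(\varrho)=(2\varrho)^\gamma$ and $\cL=a\cB$. Then
\begin{equation}\label{lift}
Q(h,h)=\int\cL H\,dv_* .
\end{equation}
Let $\psi=\log H$. With derivatives taken in $\RR^6$, we have
\[
-2\Delta\psi-|\nabla\psi|^2=I'(h)(v)+I'(h)(v_*).
\]
By symmetry in $v,v_*$ and an integration by parts,
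\[
2\int I'(h)Q(h,h)\,dv=\iint\big(2\nabla\psi\cdot\nabla\cL H-|\nabla\psi|^2\cL H\big)\,dv\,dv_* .
\]
In the new variables,
\[
\nabla F\cdot\nabla G=\tfrac12\big(\nabla_VF\cdot\nabla_VG+\partial_\varrho F\,\partial_\varrho G+\varrho^{-2}\nabla_\sigma F\cdot\nabla_\sigma G\big).
\]
Hence
\[
4\int I'(h)Q(h,h)\,dv=\iint(J_V+J_\varrho+J_\sigma)\,8\varrho^2\,dV\,d\varrho,
\]
where $J_V,J_\varrho,J_\sigma$ are the three corresponding integrals over $\SS^2$. In the rest of the proof, double integrals are taken against $b(\sigma\cdot\sigma')\,d\sigma'd\sigma$.

Since $\cB$ is symmetric, every smooth $p$ satisfies
\[
\int\big(2p\,\cB(Hp)-p^2\cB H\big)d\sigma=\int H\big(2p\,\cB p-\cB p^2\big)d\sigma=-\iint H(p'-p)^2 .
\]
Applying this to the components of $\nabla_V\psi=\xi+\xi_*$ gives
\[
\iint J_V\,8\varrho^2\,dV\,d\varrho=-\cJ(h).
\]
For $p=\partial_\varrho\psi$, the derivative also falls on $a$. As $\partial_\varrho a=\gamma a/\varrho$, Young's inequality yields
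\begin{align*}
J_\varrho&=-a\iint\frac{H+H'}2(p'-p)^2-\frac{\gamma a}{\varrho}\iint(p'-p)(H'-H)\\
&\leq\frac{\gamma^2a}{2\varrho^2}\iint\frac{(H'-H)^2}{H+H'} .
\end{align*}
Finally, $\cB$ commutes with the Laplacian of $\SS^2$, so
\[
\int\nabla_\sigma\psi\cdot\nabla_\sigma\cB H\,d\sigma=\int H\,\nabla_\sigma\psi\cdot\nabla_\sigma\cB\psi\,d\sigma .
\]
Therefore $J_\sigma=-2a\varrho^{-2}\int H\,\Gamma_2(\psi)\,d\sigma$. Since $H$ is even in $\sigma$, \eqref{sphere} and \eqref{isv} give $J_\varrho+J_\sigma\leq0$.
\end{proof}

\subsection{A change of variables}

For $z\neq0$, let $\nu_z$ be the uniform probability measure on the circle $\{n\in\SS^2:n\cdot z=0\}$.

\begin{lemm}\label{shift}
For $\Phi\geq0$, $v\in\RR^3$ and $\tau\in\RR$,
\[
\iint\Phi(u+\tau n)\,\nu_{v-u}(dn)\,du\leq\int\Phi(u)\,du .
\]
\end{lemm}

\begin{proof}
Write $u=v+\lambda\omega$ with $\omega\in\SS^2$. Then $u+\tau n=v+\tilde\lambda\tilde\omega$ with $\tilde\lambda^2=\lambda^2+\tau^2$. By rotation invariance, $\tilde\omega$ is uniformly distributed when $\omega$ is. Moreover $\lambda^2d\lambda=\lambda\tilde\lambda\,d\tilde\lambda\leq\tilde\lambda^2d\tilde\lambda$.
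\end{proof}

We parametrize collisions in the manner of Carleman:
\begin{equation}\label{carl}
v'=v+\tau n,\qquad v'_*=u,\qquad v_*=u+\tau n,
\end{equation}
with $u\in\RR^3$, $n\perp v-u$ and $\tau\in\RR$. Then
\[
|v-v_*|^2=|v-u|^2+\tau^2,\qquad\tan\frac\theta2=\frac{|\tau|}{|v-u|},
\]
and
\[
d\sigma\,dv_*=\frac{4\pi|\tau|}{|v-u|\,|v-v_*|}\,d\tau\,\nu_{v-u}(dn)\,du .
\]
To see the last formula, start from $d\sigma=2|\tau|\,|v-v_*|^{-1}dn$, with $dn$ the surface measure of $\SS^2$. Then exchange the integrations over $n$ and over the plane $v+n^\perp$. By \eqref{kernel}, for $|\tau|\leq1\leq|v-u|$,
\begin{equation}\label{lowB}
B\,d\sigma\,dv_*\geq c\,|v-u|^{\gamma+2s}\,|\tau|^{-1-2s}\,d\tau\,\nu_{v-u}(dn)\,du .
\end{equation}

\subsection{Coercivity estimate}

\begin{prop}\label{coer}
Let $a\geq0$, $E\geq1$ and $q=a+2+(a+3)/s$. There are $C,\eta_0>0$, depending only on $a$, $E$ and the kernel, with the following property. If $h$ is admissible and
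\begin{equation}\label{hydro}
\int h\,dv\geq E^{-1},\qquad\int h\,\big(\la v\ra^2+\log^+h\big)\,dv\leq E,
\end{equation}
then, for all $0<\eta\leq\eta_0$,
\begin{equation}\label{coereq}
\int\la v\ra^ah|\xi|^2dv\leq C\eta^{2s}\cJ(h)+C\eta^{-2}\big(1+\|h\|_{L^1_q}\big)\big(1+I(h)\big).
\end{equation}
\end{prop}

The idea is as follows. The functional $\cJ$ compares the increment of $\xi$ near a large velocity $v$ with its increment near a partner $u$ in the bulk. We select partners along which $h$ is almost constant. If $|\xi(v)|$ is large, then either $\cJ$ records a large increment, or $h$ grows exponentially away from $v$. The second alternative is paid for by the moments.

\begin{proof}
Write $I=I(h)$. We first note that there are $R\geq1$ and $c_0>0$, depending only on $E$, such that
\begin{equation}\label{line}
\int_{|u|\leq R}h(u)\operatorname{dist}(u,\Lambda)^2\,du\geq c_0\qquad\text{for every line }\Lambda .
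\end{equation}
Indeed, the ball of radius $R$ carries mass at least $1/(2E)$ once $R^2\geq2E^2$. A set of measure $m$ carries mass at most $Lm+E/\log L$ for every $L>1$. So the part of this ball in a sufficiently thin tube around $\Lambda$ carries mass at most $1/(4E)$.

We take $R$ to be a power of $2$. The region $|v|<2R$ contributes at most $CI$ to \eqref{coereq}. For dyadic $\lambda\geq2R$, put
\[
A_\lambda=\{\lambda\leq|v|<2\lambda\},\qquad A_\lambda^*=\{\lambda/2\leq|v|\leq4\lambda\},
\]
\[
\delta=\frac{\eta\,\lambda^{-k}}{\sqrt{1+I}},\qquad k=\frac{a+3}{2s}>1 .
\]
For $v\in A_\lambda$ and $|u|\leq R$, we have $1\leq\lambda/2\leq|v-u|\leq4\lambda$.

\smallskip\noindent{\bf Step 1. Selection of the partners.}
Call $(u,n)$ \emph{good} if $|u|\leq R$ and
\[
\delta\int_{-\delta}^{\delta}|\nabla\sqrt h(u+\tau n)|^2\,d\tau\leq\frac{h(u)}4 .
\]
For a good pair, the Cauchy--Schwarz inequality gives
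\[
|\sqrt h(u+\tau n)-\sqrt h(u)|\leq\tfrac12\sqrt h(u)\qquad\text{for }|\tau|\leq\delta .
\]
Hence
\begin{equation}\label{good}
h(u+\tau n)\geq h(u)/4,\qquad|\tau|\leq\delta .
\end{equation}

Fix $v\in A_\lambda$. By Lemma \ref{shift} and the identity $\int|\nabla\sqrt h|^2=I/4$,
\[
\iint_{|u|\leq R,\ \mathrm{not\ good}}h(u)\,\nu_{v-u}(dn)\,du\leq4\delta\cdot2\delta\cdot\frac I4\leq2\eta^2\lambda^{-2}.
\]
On the other hand, for a unit vector $e$,
\[
\int(n\cdot e)^2\,\nu_{v-u}(dn)=\frac{\operatorname{dist}(u,v+\RR e)^2}{2|v-u|^2}.
\]
So \eqref{line} implies
\[
\iint_{|u|\leq R}h(u)(n\cdot e)^2\,\nu_{v-u}(dn)\,du\geq\frac{c_0}{32\lambda^2}.
\]
Choose $\eta_0\leq1$ with $2\eta_0^2\leq c_0/64$. Subtracting the two estimates, we obtain
\begin{equation}\label{ell}
|\xi(v)|^2\leq\frac{64\lambda^2}{c_0}\iint_{\mathrm{good}}h(u)\,(n\cdot\xi(v))^2\,\nu_{v-u}(dn)\,du .
\end{equation}

\smallskip\noindent{\bf Step 2. Integration along a line.}
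In the variables \eqref{carl}, the vector appearing in \eqref{defJ} is
\[
Z(\tau)=\xi(v+\tau n)+\xi(u)-\xi(v)-\xi(u+\tau n).
\]
Its component along $n$ is
\[
n\cdot Z(\tau)=\frac d{d\tau}\log\frac{h(v+\tau n)}{h(u+\tau n)}+n\cdot\xi(u)-n\cdot\xi(v).
\]
Let $(u,n)$ be good, and choose $\tau_0=\pm\delta$ so that $\tau_0\,n\cdot\xi(v)\geq0$. Integrate from $0$ to $\tau_0$ and use \eqref{good}. This gives
\[
|n\cdot\xi(v)|\leq\frac1\delta\Big(\log^+\frac{h(v+\tau_0n)}{h(v)}+\log4\Big)+|\xi(u)|+\Big(\frac1\delta\int_{-\delta}^\delta|Z|^2d\tau\Big)^{1/2}.
\]
Because of the choice of sign, only the positive part of the logarithm occurs. No lower bound on $h$ near $v$ is needed.

Now square and multiply by $h(v)h(u)$. We use $(\log^+y)^2\leq y$, the bound \eqref{good}, and $\delta^{-1}\leq\delta^{2s}|\tau|^{-1-2s}$ for $|\tau|\leq\delta$. The result is
\begin{align}
h(v)h(u)(n\cdot\xi(v))^2\leq{}&C\delta^{-2}h(u)\big(h(v)+h(v+\delta n)+h(v-\delta n)\big)\notag\\
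&+Ch(v)h(u)|\xi(u)|^2\label{point}\\
&+C\delta^{2s}\int_{-\delta}^\delta h(v)h(u+\tau n)|Z(\tau)|^2\frac{d\tau}{|\tau|^{1+2s}} .\notag
\end{align}

\smallskip\noindent{\bf Step 3. Summation.}
Insert \eqref{point} into \eqref{ell} and integrate over $v\in A_\lambda$.

For the first line of \eqref{point}, note that $v\pm\delta n\in A^*_\lambda$. Apply Lemma \ref{shift} to $h\mathbf 1_{A^*_\lambda}$, with the roles of $u$ and $v$ exchanged. The integral of this line is then at most $C\delta^{-2}\int_{A_\lambda^*}h$.

The second line gives at most $CI\int_{A_\lambda}h$.

For the third line, use \eqref{lowB} together with $|v-u|^{\gamma+2s}\geq c/\lambda$, which follows from \eqref{range}. Its integral is at most $C\delta^{2s}\lambda\,\cJ_\lambda$, where $\cJ_\lambda$ is the part of \eqref{defJ} with $v\in A_\lambda$. Thus
\[
\lambda^a\int_{A_\lambda}h|\xi|^2dv\leq C\lambda^{a+2}(\delta^{-2}+I)\int_{A^*_\lambda}h\,dv+C\lambda^{a+3}\delta^{2s}\cJ_\lambda .
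\]
By the choice of $\delta$,
\[
\lambda^{a+3}\delta^{2s}\leq\eta^{2s},\qquad\lambda^{a+2}(\delta^{-2}+I)\leq2\eta^{-2}\lambda^q(1+I).
\]
The sets $A_\lambda$ are disjoint and the sets $A^*_\lambda$ have bounded overlap. Summing over $\lambda$ proves \eqref{coereq}.
\end{proof}

\section{Moment estimates}\label{s3}

Let
\[
D(h)=-\int Q(h,h)\log h\,dv=\frac14\iiint B\,(H'-H)\log\frac{H'}H\,d\sigma\,dv_*\,dv
\]
be the entropy dissipation. Its use for small relative velocities in the next lemma goes back to Villani \cite{Vil}; see also \cite{CCL}.

\begin{lemm}\label{mom}
Let $q\geq2$, and let $h$ be admissible with $N\geq2q+20$. Then
\[
\int Q(h,h)\la v\ra^q\,dv\leq C_q\Big(\|h\|_{L^1}+\min\big\{\|h\|_{L^{3/2}},\sqrt{D(h)}\big\}\Big)\|h\|_{L^1_q}.
\]
\end{lemm}

\begin{proof}
Put $\phi=\la v\ra^q$, $[\phi]=\phi'+\phi'_*-\phi-\phi_*$, $z=v-v_*$ and $W=\la v\ra+\la v_*\ra$. The left side equals $\frac12\iiint BH[\phi]$.

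The first and second derivatives on $\SS^2$ of the function $\sigma\mapsto\phi(V+\varrho\sigma)+\phi(V-\varrho\sigma)$ are bounded by $C|z|^2W^{q-2}$. The first order term of its Taylor expansion has zero average in the azimuthal angle. Hence
\[
|[\phi]|\leq C\theta|z|^2W^{q-2},\qquad\Big|\int b\,[\phi]\,d\sigma\Big|\leq C|z|^2W^{q-2}.
\]
Since $\gamma<0$, the region $|z|\geq1$ contributes at most $C\|h\|_{L^1}\|h\|_{L^1_q}$.

On the region $|z|<1$, we have $\la v\ra\sim\la v_*\ra$. As $\gamma>-3$, the function $|z|^{\gamma+2}$ belongs to $L^3(\{|z|<1\})$. By H\"older's inequality, this region contributes at most $C\|h\|_{L^{3/2}}\|h\|_{L^1_q}$.

Alternatively, the same contribution equals $-\frac14\iiint_{|z|<1}B(H'-H)[\phi]$. Using
\[
(H'-H)^2\leq\tfrac12(H+H')(H'-H)\log(H'/H)
\]
and the Cauchy--Schwarz inequality, we bound it by
\[
C\sqrt{D(h)}\Big(\iint_{|z|<1}|z|^{\gamma+4}W^{2q-4}hh_*\,dv\,dv_*\Big)^{1/2}\leq C\sqrt{D(h)}\,\|h\|_{L^1_q}.\qedhere
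\]
\end{proof}

\section{Local existence and continuation}\label{s4}

\subsection{The local theory}

We use the following results of Henderson, Snelson and Tarfulea. Existence, smoothing and uniqueness are proved in \cite{HST1}. Propagation of decay and continuation are proved in \cite{HST2}.

\begin{theo}[\cite{HST1,HST2}]\label{local}
Let $f_0\in\cS$ be non-negative, with $\int f_0(x,v)\,dv>0$ for all $x$. There exist $T_*\in\,]0,+\infty]$ and a classical solution $f\geq0$ of \eqref{eq} on $[0,T_*[$ with the following properties.
\begin{enumerate}
\item[(i)] For all $T<T_*$ and all $\ell$, $f\in L^\infty([0,T]\times\TT^3;L^\infty_\ell)$. The solution is unique in this class.
\item[(ii)] For $t>0$, $f$ is strictly positive and $C^\infty$. All its derivatives belong to $L^\infty([t_0,T]\times\TT^3;L^\infty_\ell)$ for $0<t_0<T<T_*$ and all $\ell$.
\item[(iii)] If $T_*<\infty$, then for some $\ell$,
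\[
\sup_{t<T_*,\ x\in\TT^3}\|f(t,x,\cdot)\|_{L^{3/2}_\ell}=+\infty .
\]
\end{enumerate}
\end{theo}

The criterion of \cite{HST2} asks for bounds on the mass and energy densities and, when $\gamma+2s\leq0$, on a polynomially weighted $L^p_v$ norm with $p>3/(3+\gamma+2s)$. By \eqref{range}, $p=3/2$ is allowed, which gives the form (iii).

\subsection{Regularization}

A solution is not admissible in the sense of Section \ref{s2}, so we add a small polynomial tail to it. Integrals over $\TT^3$ are taken with the normalized measure.

\begin{lemm}\label{reg}
Let $f$ be as in Theorem \ref{local}, and let $0<t_0<T<T_*$ and $N\geq20$. For $0<\varepsilon<1$, put $h=f+\varepsilon w$ with $w=\la v\ra^{-N}$. Then $h(t,x,\cdot)$ is admissible, uniformly on $[t_0,T]\times\TT^3$, and
\[
\partial_th+v\cdot\nabla_xh=Q(h,h)+S_\varepsilon,\qquad|S_\varepsilon|\leq C\varepsilon\la v\ra^{5-N},
\]
with $C$ independent of $\varepsilon$. Moreover,
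\begin{equation}\label{err}
\lim_{\varepsilon\to0}\int_{t_0}^T\iint\big(|I'(h)|+1+|\log h|+\la v\ra^{N-9}\big)|S_\varepsilon|\,dv\,dx\,dt=0 .
\end{equation}
\end{lemm}

\begin{proof}
Admissibility follows from Theorem \ref{local} (ii). By \eqref{lift},
\[
S_\varepsilon=-\varepsilon\int\cL F\,dv_*,\qquad F=fw_*+wf_*+\varepsilon ww_* .
\]
The function $F$ and its derivatives are $O(W^{-N})$, where $W=\la v\ra+\la v_*\ra$. Taylor's formula on the sphere gives
\[
|\cL F|\leq C|v-v_*|^\gamma\la v-v_*\ra^2W^{-N}.
\]
Integration in $v_*$ proves the bound on $S_\varepsilon$.

Since $|\log h|\leq C(1+|\log\varepsilon|+\log\la v\ra)$, the last three terms in \eqref{err} contribute $O(\varepsilon(1+|\log\varepsilon|))$. For the first term,
\[
|I'(h)S_\varepsilon|\leq C\la v\ra^5\,\frac{\varepsilon w}h\Big(|\Delta_vf|+\frac{|\nabla_vf|^2}f+w\Big).
\]
Taylor's formula and $f\geq0$ give Glaeser's inequality in the local form
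\[
\frac{|\nabla_vf|^2}{f}(v)\leq C\sup_{|u-v|\leq1}\big(f+|\nabla^2_vf|\big)(u).
\]
So $\la v\ra^5$ times the bracket is integrable. The factor $\varepsilon w/h$ is at most $1$ and tends to $0$ pointwise, because $f>0$. Dominated convergence completes the proof.
\end{proof}

We shall also use the following standard facts. First, by subadditivity and lower semicontinuity,
\begin{equation}\label{conv}
I(f+\varepsilon w)\leq I(f)+\varepsilon I(w),\qquad I(f)\leq\liminf_{\varepsilon\to0}I(f+\varepsilon w).
\end{equation}
Second, by the Sobolev inequality for $\sqrt g$ and H\"older's inequality,
\begin{equation}\label{sob}
\|g\|_{L^3}\leq CI(g),\qquad\|g\|_{L^{3/2}_\ell}\leq\|g\|_{L^1_{2\ell}}^{1/2}\|g\|_{L^3}^{1/2}.
\end{equation}
The second inequality in \eqref{sob} also holds for complex-valued $g$.

\section{Global existence}\label{s5}

In this section we prove Theorem \ref{main}. The mass density of $f_0$ is a positive constant, so Theorem \ref{local} applies. It remains to show that $f$ is helical and that $T_*=+\infty$.

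\subsection{The reduced equation}

By uniqueness, $f$ does not depend on $x_1,x_2$. The transport term is then $v_3\partial_{x_3}f$, and both this term and $Q$ commute with the rotations $R_\alpha$ acting on $v$ alone. Hence, for every $y\in\RR$, the function $f(t,x+ye_3,R_{\kappa y}v)$ solves \eqref{eq}. By \eqref{hel} it has the same datum as $f$. Using uniqueness again,
\[
f(t,x,v)=g(t,R_{-\kappa x_3}v),\qquad g(t,v)=f(t,0,v).
\]
The profile $g$ satisfies
\begin{equation}\label{red}
\partial_tg+U\cdot\nabla_vg=Q(g,g),\qquad U(v)=-\kappa v_3\,e_3\times v .
\end{equation}
The field $U$ is divergence free and tangent to the spheres $|v|=\mathrm{const}$. It therefore changes neither the radial moments nor the entropy. In particular, the mass and energy of $g$ are conserved.

Suppose that $T_*<\infty$, and set $t_0=T_*/2$. Fix $q\geq3+4/s$, $N=2q+20$ and $T\in\,]t_0,T_*[$. Let $h=g+\varepsilon w$. Since $w$ is radial, Lemma \ref{reg} gives
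\begin{equation}\label{redh}
\partial_th+U\cdot\nabla_vh=Q(h,h)+S_\varepsilon\qquad\text{on }[t_0,T].
\end{equation}
By symmetry, \eqref{err} holds for \eqref{redh} without the integration in $x$. Below, $e_\varepsilon(t)$ denotes non-negative functions that tend to $0$ in $L^1(t_0,T)$ as $\varepsilon\to0$. We take $\varepsilon$ small, depending on $T$, so that their integrals are at most $1$. The constants $C$ and $E$ may depend on $q$, $\kappa$, $T_*$ and $g(t_0)$, but not on $T$ or $\varepsilon$.

\subsection{Entropy and moments}

From \eqref{redh},
\[
\frac d{dt}\int h\log h\,dv+D(h)\leq e_\varepsilon .
\]
The negative part of $h\log h$ is controlled by the mass and the energy. Hence $h(t)$ satisfies \eqref{hydro} on $[t_0,T]$ with a fixed $E$, and
\[
\int_{t_0}^TD(h)\,dt\leq C .
\]
Lemma \ref{mom} gives
\[
\frac d{dt}\|h\|_{L^1_q}\leq C\big(1+\sqrt{D(h)}\big)\|h\|_{L^1_q}+e_\varepsilon .
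\]
By Gronwall's lemma,
\begin{equation}\label{Mq}
\sup_{[t_0,T]}\|h\|_{L^1_q}\leq C .
\end{equation}

\subsection{A priori estimate of the Fisher information}

Since $U$ is divergence free, the drift contributes to $\frac d{dt}I(h)$ only through its commutator with $\nabla_v$. This contribution is
\[
-2\sum_{i,j}\int h\,\partial_iU_j\,\xi_i\xi_j\,dv=2\kappa\int h\,\xi_3\,(e_3\times v)\cdot\xi\,dv .
\]
Together with Lemma \ref{diss}, this yields
\[
\frac d{dt}I(h)+\frac14\cJ(h)\leq2|\kappa|\int\la v\ra h|\xi|^2dv+e_\varepsilon .
\]
Apply Proposition \ref{coer} with $a=1$. The moment it requires has order $3+4/s$ and is bounded by \eqref{Mq}. Choose $\eta$ so small that the term containing $\cJ(h)$ is absorbed by the left side. We obtain
\[
\frac d{dt}I(h)\leq C\big(1+I(h)\big)+e_\varepsilon .
\]
Now use Gronwall's lemma, let $\varepsilon\to0$ with the help of \eqref{conv}, and then let $T\to T_*$. It follows that
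\[
\sup_{t_0\leq t<T_*}\Big(I(g(t))+\|g(t)\|_{L^1_q}\Big)<\infty
\]
for every $q$. By \eqref{sob}, $g(t)$ is bounded in $L^{3/2}_\ell$ for every $\ell$. Since
\[
\|f(t,x,\cdot)\|_{L^{3/2}_\ell}=\|g(t)\|_{L^{3/2}_\ell}\qquad\text{for all }x,
\]
this contradicts Theorem \ref{local} (iii). Thus $T_*=+\infty$. The remaining assertions of Theorem \ref{main} are contained in Theorem \ref{local}. \qed

\section{A macroscopic blow-up criterion}\label{s6}

We now prove Theorem \ref{crit}. Put $m=7(M+1)$ and $t_0=T_*/2$. For each $t\in[t_0,T_*[$, the map $\varphi\mapsto\rho_\varphi(t)$ is bounded from $C^M_b(\RR^3)$ to $C^m(\TT^3)$, locally uniformly in $t$. Suppose that the conclusion fails. Then the Banach--Steinhaus theorem gives
\begin{equation}\label{obs}
\|\rho_\varphi(t)\|_{C^m}\leq C\|\varphi\|_{C^M_b},\qquad t_0\leq t<T_*,\quad\varphi\in C^M_b .
\end{equation}
We shall contradict Theorem \ref{local} (iii). In this section, constants are independent of $t\in[t_0,T_*[$. Set
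\[
\mathcal I_v(t)=\iint\frac{|\nabla_vf|^2}f\,dx\,dv,\qquad\mathcal I_x(t)=\iint\frac{|\nabla_xf|^2}f\,dx\,dv .
\]
Let $f_k(t,v)$, $k\in\ZZ^3$, be the Fourier coefficients of $f$ in $x$.

\subsection{Spatial regularity}

\begin{lemm}\label{four}
Under \eqref{obs},
\[
\|f_k\|_{L^1}\leq C\big(1+\mathcal I_v^{1/2}\big)\la k\ra^{-7},\qquad\mathcal I_x\leq C\big(1+\mathcal I_v^{1/2}\big).
\]
\end{lemm}

\begin{proof}
By \eqref{obs},
\[
\Big|\int f_k\varphi\,dv\Big|\leq C\la k\ra^{-m}\|\varphi\|_{C^M_b}.
\]
Let $\chi_\lambda$ be a standard even mollifier in $v$ at scale $\lambda\leq1$. Testing with $\varphi=\zeta*\chi_\lambda$, where $|\zeta|\leq1$, we get
\[
\|f_k*\chi_\lambda\|_{L^1}\leq C\lambda^{-M}\la k\ra^{-m}.
\]
On the other hand, by the conservation of mass and the Cauchy--Schwarz inequality,
\[
\|f_k-f_k*\chi_\lambda\|_{L^1}\leq C\lambda\iint|\nabla_vf|\,dx\,dv\leq C\lambda\,\mathcal I_v^{1/2}.
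\]
The choice $\lambda=\la k\ra^{-7}$ proves the first estimate.

A non-negative $C^2$ function $F$ on $\RR$ satisfies $|F'|^2\leq2F\|F''\|_{L^\infty}$. Applying this in each variable $x_j$,
\[
\mathcal I_x\leq2\sum_j\int\sup_x|\partial^2_{x_j}f|\,dv\leq2\sum_k|k|^2\|f_k\|_{L^1}.
\]
The second estimate now follows from the first.
\end{proof}

\subsection{Closing the estimates}

{\bf Step 1. The Fisher information.}
Let $h=f+\varepsilon w$ be as in Lemma \ref{reg}. The transport term contributes
\[
-2\iint\frac{\nabla_xh\cdot\nabla_vh}h\,dx\,dv
\]
to $\frac d{dt}\int I(h)\,dx$. By Lemma \ref{diss}, the contribution of $Q(h,h)$ is non-positive. Moreover $|\nabla_xh|^2/h\leq|\nabla_xf|^2/f$. Integrating in time and letting $\varepsilon\to0$, we deduce from \eqref{err} and \eqref{conv} that
\[
\mathcal I_v(t)\leq\mathcal I_v(t_0)+2\int_{t_0}^t(\mathcal I_x\mathcal I_v)^{1/2}\,dt' .
\]
By Lemma \ref{four}, the integrand is at most $C(1+\mathcal I_v)$. So $\mathcal I_v$ is bounded on $[t_0,T_*[$. Lemma \ref{four} and \eqref{sob} then give
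\begin{equation}\label{fk}
\|f_k\|_{L^1}\leq C\la k\ra^{-7},\qquad\|f_k\|_{L^3}\leq\int\|f\|_{L^3_v}\,dx\leq C .
\end{equation}
Hence $\|f_k\|_{L^{3/2}}\leq C\la k\ra^{-7/2}$. Summing over $k\in\ZZ^3$,
\begin{equation}\label{unw}
\sup_x\big(\|f\|_{L^1}+\|f\|_{L^{3/2}}\big)\leq C .
\end{equation}

\smallskip\noindent{\bf Step 2. Moments.}
Fix $q\geq2$, and apply Lemma \ref{mom} to $h$ with $N=2q+20$. By \eqref{unw} and \eqref{err},
\[
\frac d{dt}\int\|h\|_{L^1_q}\,dx\leq C_q\int\|h\|_{L^1_q}\,dx+e_\varepsilon,
\]
where $e_\varepsilon\to0$ in $L^1(t_0,T)$ for each $T<T_*$. By Gronwall's lemma, after letting $\varepsilon\to0$,
\[
\|f_k\|_{L^1_q}\leq\int\|f\|_{L^1_q}\,dx\leq C_q\qquad\text{for every }q .
\]

\smallskip\noindent{\bf Step 3. Conclusion.}
Interpolating the last bound with \eqref{fk},
\[
\|f_k\|_{L^1_{2\ell}}\leq\|f_k\|_{L^1}^{13/14}\|f_k\|_{L^1_{28\ell}}^{1/14}\leq C_\ell\la k\ra^{-13/2}.
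\]
By \eqref{sob} and \eqref{fk}, $\|f_k\|_{L^{3/2}_\ell}\leq C_\ell\la k\ra^{-13/4}$, which is summable over $\ZZ^3$. Therefore $\sup_x\|f\|_{L^{3/2}_\ell}$ is bounded on $[t_0,T_*[$ for every $\ell$. This contradicts Theorem \ref{local} (iii) and proves Theorem \ref{crit}. \qed

\begin{rema}
Theorem \ref{main} does not follow from Theorem \ref{crit}. For a helical solution, each derivative of $\rho_\varphi$ in $x$ costs one derivative of $\varphi$, whereas Theorem \ref{crit} needs about seven derivatives in $x$ for each derivative of $\varphi$. Correspondingly, $\mathcal I_x$ is then a weighted Fisher information in $v$, rather than a term of lower order as in Lemma \ref{four}. This is why Proposition \ref{coer} is needed.
\end{rema}

\end{document}
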